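# The asymptotic dimension of CAT(0) groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every CAT(0) space of bounded geometry has finite asymptotic dimension. We then show that a group acting geometrically on a CAT(0) space $X$ has asymptotic dimension exactly $\dim\partial X+1$.

## 1. Introduction

Hruska and Kleiner [HK] showed that a group acting geometrically on a CAT(0) space with isolated flats is relatively hyperbolic, and that its boundary is a group invariant. Behind their work is a general question: how much of the theory of hyperbolic groups survives in nonpositive curvature?

A central case concerns Gromov's asymptotic dimension. Hyperbolic groups satisfy $\operatorname{asdim}\Gamma=\dim\partial\Gamma+1$ (Buyalo–Lebedeva [BL]). For CAT(0) groups, $\dim\partial X$ is finite [Sw] and $\operatorname{asdim}\Gamma\ge\dim\partial X+1$ [GM]. Whether $\operatorname{asdim}\Gamma$ is even finite is a well-known open problem [M]. Finiteness was known for:

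- groups with isolated flats, by [HK] and Osin [O];
- symmetric spaces [CG], Coxeter groups [DJ] and buildings [DS];
- finite-dimensional CAT(0) cube complexes (Wright [W]);
- CAT(0) 3-manifolds (Jørgensen–Lang [JL], Papasoglu–Swenson [PS]);
- two-dimensional systolic complexes (Blufstein–Chepoi–Gui–Osajda [BCGO]).

The last paper, from November 2026, lists the problem as open even for two-dimensional CAT(0) complexes [BCGO, Question 5.1]. We solve it in general and determine the exact value.

A metric space has *bounded geometry* if there is a function $\Pi(r,\varepsilon)$ bounding the size of every subset of an $r$-ball whose pairwise distances exceed $\varepsilon$. Proper cocompact spaces have bounded geometry. So do Hadamard manifolds with curvature bounded below.

**Theorem A.** *Every complete CAT(0) space of bounded geometry has finite asymptotic dimension, bounded in terms of $\Pi$.*

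**Theorem B.** *If $\Gamma$ acts geometrically on a proper CAT(0) space $X$, then*
$$\operatorname{asdim}\Gamma=\dim\partial X+1 .$$

In particular, all CAT(0) groups are exact and embed coarsely in Hilbert space. The fundamental group of a closed nonpositively curved $n$-manifold has asymptotic dimension $n$. For a virtually torsion-free CAT(0) group, such as a finitely generated Coxeter group, the asymptotic dimension equals the virtual cohomological dimension.

Part of the proof needs no curvature assumption.

**Theorem C.** *Let $\Gamma$ be a group of type $FP_\infty$ with finite asymptotic dimension. Let $q\ge0$ be least such that $H^k(\Gamma;\mathbb Z\Gamma)=0$ for all $k>q$. Then $q\le\operatorname{asdim}\Gamma\le q+1$.*

For example, the mapping class group of a closed orientable surface of genus $g\ge2$ has finite asymptotic dimension [BBF], and $q=4g-5$ by Harer's theorem. Its asymptotic dimension is therefore $4g-5$ or $4g-4$. The upper bound in [BHS] is quadratic in $g$.

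**Outline and sources of ideas.** Section 2 proves Yu's property A using a random walk aimed at a target. The estimate is of Kakutani type, and is related to the exponent $1/2$ in Guentner and Kaminker's criterion for exactness.

Section 3 is the main step. It uses property A to move $X$ a bounded distance so that every ball of a given radius lands near a Euclidean convex set. This replaces the isolated flats hypothesis. The induction is inspired by the refining sequences of Leeb and Caprace, and by Lytchak and Schroeder's work on affine functions.

Sections 4 and 5 turn this map into covers. They adapt the long thin covers of Bartels–Lück–Reich and Kasprowski–Rüping [KR], and a general position argument in the style of Lindenstrauss. Section 6 finds the exact value by obstruction theory, in the spirit of [D], rounding real cochains to integral ones as in [CDMW].

### Conventions

In Sections 2–5, $X$ is a complete CAT(0) space with packing bound $\Pi$. The letter $C$ denotes constants that depend only on $\Pi$. Balls are closed. We fix a maximal set $V\subset X$ with pairwise distances $>1$.

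We use the following form of the definition: $\operatorname{asdim}X\le N$ if for every $R$ there is a map $c:X\to X$ of bounded displacement that takes at most $N+1$ values on each $R$-ball.

Let $\mathcal X$ be the class of complete CAT(0) spaces obeying the bound $\Pi$. It is closed under passing to closed convex subsets. Every pointed sequence in $\mathcal X$ subconverges to a member of $\mathcal X$ in the pointed Gromov–Hausdorff sense. Fix $n$ such that no member of $\mathcal X$ contains $\mathbb R^{n+1}$ isometrically.

A *$\delta$-embedding* is a map that changes distances by at most $\delta$. To *pass to a limit* is to take a subsequence along which the pointed spaces, subsets and maps in question converge. If $\delta_i\to0$, a limit of $\delta_i$-embeddings is an isometric embedding.

We use three standard facts about CAT(0) spaces. The first two follow from Reshetnyak's quadrilateral comparison [St, §2].

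**(F1)** The function $z\mapsto d(z,a)^2-d(z,b)^2$ is $2d(a,b)$-Lipschitz.

**(F2)** If $m=\operatorname{mid}(a,b)$ and $m'=\operatorname{mid}(a',b')$ are midpoints, then
$$d(m,m')^2\le\tfrac12d(a,a')^2+\tfrac12d(b,b')^2-\tfrac14\big(d(a,b)-d(a',b')\big)^2 .$$

**(F3)** If segments $[o_i,a_i]$ converge to a ray in a limit space, then $d(\cdot,a_i)-d(o_i,a_i)$ converges to the Busemann function of that ray.

For (F3), let $a_t\in[o,a]$ be at distance $t$ from $o$, and put $\beta=d(z,a)-d(o,a)$. Comparison gives the uniform estimate $t+\beta\le d(z,a_t)\le((t+\beta)^2+d(o,z)^2)^{1/2}$.

## 2. Property A

**Proposition 2.1.** *For all $r,\varepsilon>0$ there are $S$ and probability measures $\mu_x$ on $V\cap B(x,S)$, for $x\in X$, such that $\|\mu_x-\mu_y\|_1\le\varepsilon$ whenever $d(x,y)\le r$.*

*Proof.* For $z\in X$, let $u_z\in\ell^2(V)$ be the unit vector proportional to $v\mapsto\max(0,2-d(z,v))$. The map $z\mapsto u_z$ is $C$-Lipschitz. Take $s\ge r+3$. Let $\theta(t)$ be $\pi/2$ for $t\le s$, zero for $t\ge2s$, and linear in between.

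Define a random walk on $V$ aimed at $x$. At $v$, with $D=d(v,x)$, it stops with probability $\sin^2\theta(D)$. Otherwise, let $z\in[v,x]$ be at distance $3$ from $v$, and move to $v'$ with probability $u_z(v')^2$. Every move reduces the distance to $x$ by at least $1$. So the walk stops, and it does so in $B(x,2s)$. Let $\mu_x^v$ be the law of its final position when started at $v$.

The square roots of the one-step probabilities form the unit vector
$$U(v,x)=\big(\sin\theta(D),\ \cos\theta(D)\,u_z\big)\in\mathbb R\oplus\ell^2(V).$$
Let $d(x,y)\le r$. If $D>s$, the points $z$ for $x$ and for $y$ are within $6r/D$ of each other, by convexity of the metric. The two values of $\theta$ differ by at most $\pi r/2s$, and they agree if $D>3s$. Hence $\|U(v,x)-U(v,y)\|\le Cr/\max(D,s)$, and so
$$\langle U(v,x),U(v,y)\rangle\ge1-Cr^2/\max(D,s)^2 .$$

Put $A(v)=\sum_w\sqrt{\mu_x^v(w)\mu_y^v(w)}$. Conditioning on the first step and applying Cauchy–Schwarz gives
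$$A(v)\ge\langle U(v,x),U(v,y)\rangle\,\min_{v'}A(v').$$
Here $v'$ runs over the possible moves of the walk aimed at $x$, and an empty minimum is $1$. Iterating,
$$1-A(v)\le Cr^2\Big(s^{-2}+\sum_{i\ge0}(s+i)^{-2}\Big)\le Cr^2/s .$$
Therefore $\|\mu^v_x-\mu^v_y\|_1\le2\sqrt{2(1-A(v))}\le Cr/\sqrt s$. Fix one starting point $v$ for all $x$, and take $s$ large. ∎

## 3. Flattening all balls at once

Let $\mathcal K_k$ consist of the compact convex subsets of $\mathbb R^n$, together with the compact convex subsets of products $\mathbb R^k\times Y\in\mathcal X$. By the choice of $n$, the class $\mathcal K_{n+1}$ contains only the former.

A *$(k,\delta)$-model* of a set $E\subset X$ is a $\delta$-embedding $e:Q\to X$, with $Q\in\mathcal K_k$, such that $d(z,e(Q))\le\delta$ for all $z\in E$.

**Proposition 3.1.** *For $0\le k\le n+1$ there is $\lambda_k$ with the following property. For all $r\ge1$ and $\delta>0$ there is a map $p:X\to X$ of bounded displacement such that:*

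1. *$d(px,py)\le\lambda_k(d(x,y)+1)$ whenever $d(x,y)\le r$;*
2. *every set $p(B(x,r))$ has a $(k,\delta)$-model.*

For $\delta\le1$, we may intersect $Q$ with a ball and so assume in (2) that $\operatorname{diam}Q\le2\lambda_k(r+1)+10$.

For a function $f$ on $X$, write
$$\operatorname{def}f(z,z')=\tfrac12f(z)+\tfrac12f(z')-f(\operatorname{mid}(z,z')).$$

We attach two functions to a $\delta$-embedding $e:Q\to X$ with $Q\in\mathcal K_k$. If $Q\subset\mathbb R^n$, put $H=0$. Otherwise $Q\subset\mathbb R^k\times Y$; choose any $y_0\in Y$ and put $H(a,y)=\sqrt{1+d(y,y_0)^2}$. In both cases $H$ is convex and $1$-Lipschitz. Define
$$g(z)=d(z,e(Q)),\qquad h(z)=\inf_{c\in Q}\big(H(c)+d(z,ec)\big).$$
Both functions are $1$-Lipschitz, and $|h\circ e-H|\le\delta$. By (F2), $e$ preserves midpoints up to an error $\sigma=2\sqrt{\delta(\operatorname{diam}Q+\delta)}$. Convexity of the metric then gives
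$$\operatorname{def}g\ge-\sigma,\qquad\operatorname{def}h\ge-\sigma.\tag{3.1}$$

**Lemma 3.2.** *Let $k\le n$. For all $\rho,\delta>0$ there is $\gamma>0$ with the following property. Let $g,h$ be attached to a $\gamma$-embedding of some $Q\in\mathcal K_k$. Let $D\subset X$ be nonempty, of diameter at most $2\rho$, and suppose that for all $z,z'\in D$*
$$d(\operatorname{mid}(z,z'),D)\le\gamma,\qquad g(z)\le\gamma,\qquad\operatorname{def}h(z,z')\le\gamma .$$
*Then $D$ has a $(k+1,\delta)$-model.*

*Proof.* Take counterexamples $D_i,Q_i,e_i$ with $\gamma_i\to0$, and pass to a limit. The sets $D_i$ converge to a compact convex set $D$. It suffices to show that $D$ is isometric to a member of $\mathcal K_{k+1}$, since the approximations $D\to D_i$ are then models.

Approximate inverses of the $e_i$ give $5\gamma_i$-embeddings $D_i\to Q_i$. If infinitely many $Q_i$ lie in $\mathbb R^n$, then $D$ embeds isometrically in $\mathbb R^n$ and we are done. Otherwise the limit is an isometric embedding $D\subset\mathbb R^k\times Y\in\mathcal X$. Let $E\subset Y$ be the projection of $D$. It is convex.

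Up to additive constants, the functions $H_i$ subconverge to a function $H$ on $Y$. By (F3), either $H=\sqrt{1+d(\cdot,y_0)^2}$ for some $y_0$, or $H$ is a Busemann function. The hypothesis on $\operatorname{def}h$ shows that $H$ is affine on segments in $E$.

In the first case $H$ is strictly convex. So $E$ is a point, and $D$ embeds in $\mathbb R^k\subset\mathbb R^n$.

In the second case, let $c_y$ be the ray from $y\in E$ to the centre of $H$. For $y,y'\in E$, put $m=\operatorname{mid}(y,y')$ and $m_t=\operatorname{mid}(c_y(t),c_{y'}(t))$. Then
$$H(m_t)\le\tfrac12(H(y)+H(y'))-t=H(m)-t,$$
so $d(m,m_t)\ge t$. Now (F2) forces $d(c_y(t),c_{y'}(t))=d(y,y')$.

Move the base point of $Y$ to infinity along one of these rays and pass to a limit. The rays become parallel lines, and $E$ embeds isometrically in their parallel set. That set is convex and splits as $\mathbb R\times Y'$ [BH, II.2.14]. Thus $D$ embeds isometrically in $\mathbb R^{k+1}\times Y'\in\mathcal X$. ∎

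*Proof of Proposition 3.1.* For $k=0$, take the identity map. Assume the statement for $k$, and put $\lambda_{k+1}=2\lambda_k+1$. Given $r$ and $\delta$, make the following choices in order.

- Put $\rho=\lambda_{k+1}(r+1)$, and take $\gamma$ from Lemma 3.2.
- Take $T$ large in terms of $\rho$, $\gamma$ and $\Pi$.
- Take $\mu_x$ and $S\ge r$ from Proposition 2.1, with $\varepsilon=T^{-4}$.
- Take $p$ from the inductive hypothesis, with radius $S$ and error $\delta'\le\min(\gamma,T^{-4})$.

For $w\in V$, let $g_w,h_w$ be attached to a model of $p(B(w,S))$. We take $\delta'$ so small that (3.1) holds with $\sigma=T^{-4}$. Define
$$G_x(z)=\frac{d(z,px)^2}{2T}+\sum_w\mu_x(w)\big(h_w(z)+T^2g_w(z)\big),$$
and let $p'x$ be a minimum point of $G_x$. The sum is $(T^2+1)$-Lipschitz, so $d(px,p'x)\le2T(T^2+1)$. Hence $p'$ has bounded displacement.

*Condition (1).* Put $\tau=(T^2+1)T^{-4}$. Then $\operatorname{def}G_x(z,z')\ge d(z,z')^2/8T-\tau$, and hence
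$$G_x(z)-\min G_x\ge d(z,p'x)^2/4T-2\tau .$$
Let $d(x,y)\le r$ and $t=d(p'x,p'y)$. By (F1), $G_x-G_y$ is $(d(px,py)/T+\tau)$-Lipschitz. Therefore
$$\frac{t^2}{2T}-4\tau\le\big(G_x(p'y)-\min G_x\big)+\big(G_y(p'x)-\min G_y\big)\le\Big(\frac{d(px,py)}T+\tau\Big)t .$$
For large $T$ this gives $t\le2d(px,py)+1$, which proves (1). It also shows that $p'(B(x,r))$ is contained in
$$D=\{z\in B(p'x,\rho):G_x(z)\le\min G_x+\eta\},\qquad\eta=\rho^2/T .$$

*Condition (2).* We check the hypotheses of Lemma 3.2 for $D$. Let $m$ be the midpoint of two points of $D$. Put $m_0=p'x$ and $m_{i+1}=\operatorname{mid}(m,m_i)$. By induction,
$$G_x(m_i)-\min G_x\le(1-2^{-i})(\eta+\tau)+2\tau .$$
Fix $i$ with $2^{-i}\rho\le\gamma$. Since $\tau/\eta\to0$ as $T\to\infty$, we have $m_i\in D$ for large $T$. So $d(m,D)\le\gamma$.

Next let $z\in D$ and $t=d(z,px)$. Since $g_w(px)\le\delta'$ for $w$ in the support of $\mu_x$,
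$$\eta\ge G_x(z)-G_x(px)\ge\frac{t^2}{2T}-t-1+T^2\sum_w\mu_x(w)g_w(z).$$
As $t^2/2T-t\ge-T/2$, this gives $\sum_w\mu_x(w)g_w(z)=O(1/T)$. For $z,z'\in D$ we have $\operatorname{def}G_x(z,z')\le\eta$, and therefore
$$\sum_w\mu_x(w)\big(\operatorname{def}h_w(z,z')+T^{-4}\big)\le\eta+\tau=O(1/T).$$
All terms in these two sums are nonnegative, and the implied constants depend only on $\rho$.

Add these estimates over all points and pairs of a $\gamma/4$-dense subset of $D$ of size at most $\Pi(\rho,\gamma/4)$. For large $T$, some single $w$ has $g_w\le\gamma/2$ and $\operatorname{def}h_w\le\gamma/2$ on that subset. Since $g_w$ and $h_w$ are $1$-Lipschitz, $g_w\le\gamma$ and $\operatorname{def}h_w\le\gamma$ on all of $D$. Lemma 3.2 now gives (2). ∎

## 4. Slowly varying convex bodies and discs

Call convex bodies $A,A'\subset\mathbb R^n$ *$\theta$-close* if there are $a\in A$ and $a'\in A'$ with
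$$(1-\theta)A'+\theta a\subset A,\qquad(1-\theta)A+\theta a'\subset A'.$$
Then $A\cup A'$ lies in a $(1-\theta)^{-1}$-dilate of $A$, and also in one of $A'$. Write $m_A$ for the uniform probability measure on $A$, and $c_A$ for its centroid. For $\theta\le1/2$ it follows that
$$A'-A'\subset2(A-A),\qquad\|m_A-m_{A'}\|_1\le C\theta,\qquad c_{A'}-c_A\in C\theta(A-A).\tag{4.1}$$

**Proposition 4.1.** *Let $R\ge1$, $T\ge4R$, $\theta=2R/T$ and $0<\beta\le1$. There are convex bodies $K_x\subset Q_x\subset\mathbb R^n$ and Borel $\beta$-embeddings $e_x:Q_x\to X$, for $x\in X$, such that:*

1. *$\operatorname{diam}K_x\le CT$, and $e_x(K_x)$ lies within uniformly bounded distance of $x$.*
2. *If $d(x,y)\le R$, there is an isometry $g=g_{xy}$ of $\mathbb R^n$ such that $gK_y\subset Q_x$, the bodies $gK_y$ and $K_x$ are $\theta$-close, and $d(e_xga,e_ya)\le\beta$ for all $a\in K_y$.*

*Proof.* Put $\beta'=\beta/10$ and $\delta_1=\theta\beta'/2$. Choose $r\ge2R$ large and then $\delta$ small. Apply Proposition 3.1 with $k=n+1$ and radius $2r$.

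We obtain compact convex sets $Q_x^0\subset\mathbb R^n$, maps $e_x:Q^0_x\to X$, and maps $P_x:B(x,2r)\to Q_x^0$, such that $e_x$ is a $\delta$-embedding and $d(e_xP_xu,pu)\le2\delta$. By precomposing with a fine finite-valued approximation of the identity, we may take $e_x$ Borel. Extend $e_x$ to $\mathbb R^n$ using nearest point projection to $Q^0_x$. Note that $|P_xu-P_xx|\le C(d(u,x)+1)$.

Let $\mathcal M_x$ be the set of finitely supported probability measures $\nu$ on $B(x,r)$ with $\int d(x,\cdot)^2d\nu\le T^2$. Let $K^0_x\subset Q^0_x$ be the closure of $\{\int P_x\,d\nu:\nu\in\mathcal M_x\}$. With $\mathbb B$ the unit ball, put
$$K_x=K_x^0+\beta'\mathbb B,\qquad Q_x=Q^0_x+2\beta'\mathbb B .$$
Then $e_x$ is a $\beta$-embedding on $Q_x$, and (1) holds.

Let $d(x,y)\le R$ and $E=B(y,r+R)$. If $\delta$ is small enough, there is an isometry $g$ of $\mathbb R^n$ with
$$|gP_y-P_x|\le\delta_1\ \text{ on }E,\qquad d(e_xg,e_y)\le\delta_1\ \text{ on }\overline{\operatorname{conv}}\,P_y(E).\tag{4.2}$$
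Indeed, in a limit with $\delta\to0$, the maps $e_x,e_y$ become isometric embeddings of convex sets into one CAT(0) space. The intersection of their images is convex and contains the limit of $p(E)$. On this intersection the two charts differ by an isometry between convex subsets of $\mathbb R^n$. That isometry extends to the required $g$.

By (4.2), $gK_y\subset Q_x$, and $d(e_xg,e_y)\le\beta$ on $K_y$. It remains to prove closeness.

Given $\nu\in\mathcal M_y$, move the mass outside $B(x,r)$ to $x$, obtaining $\nu'$. This changes $\int P_x\,d\nu$ by at most $CT^2/r$, which is at most $\delta_1$ for large $r$. Since $(1-\theta)(T+R)^2\le T^2$, the mixture of $\nu'$ with weight $1-\theta$ and the point mass at $x$ with weight $\theta$ lies in $\mathcal M_x$. Hence
$$(1-\theta)gK_y^0+\theta P_xx\subset K^0_x+\theta\beta'\mathbb B,$$
and so $(1-\theta)gK_y+\theta P_xx\subset K_x$. The other inclusion is proved in the same way. ∎

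Write $B^j(L)$ for the $L$-ball about the origin of $\mathbb R^j$.

**Corollary 4.2.** *For every $R\ge1$ there is $R'\ge10$ such that the following holds for all $L\ge2R'$. There is a partition $X=X_0\sqcup\dots\sqcup X_n$, and for each $x\in X_j$ a $(1/L)$-embedding $\varphi_x:B^j(L)\to X$, such that:*

1. *$\sup_xd(x,\varphi_x(0))<\infty$.*
2. *If $x,y\in X_j$ and $d(x,y)\le R$, there is an isometry $g'$ of $\mathbb R^j$ with $|g'(0)|\le R'$ and $d(\varphi_y(a),\varphi_x(g'a))\le1$ for $|a|\le L-R'$.*

*Proof.* Choose $M$ large in terms of $L$, and put $\Lambda_j=M^{n+1-j}L$. Apply Proposition 4.1 with $\beta=1/L$, and with $T$ large in terms of $R\Lambda_1$.

Let $c_x$ be the centroid of $K_x$, and put $W_x=(K_x-K_x)/(n+1)$. The classical centroid inequality gives $c_x+W_x\subset K_x$. By John's theorem there is an ellipsoid $E_x$, centred at $0$, with $E_x\subset W_x\subset\sqrt nE_x$. Let $a_1\ge\dots\ge a_n$ be its semiaxes.

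Put $x$ in $X_j$, where $j$ is the largest index with $a_j\ge\Lambda_j$, or $j=0$ if there is none. Let $F_x\cong\mathbb R^j$ be the span of the first $j$ axes. Then $W_x$ contains the $\Lambda_j$-ball of $F_x$, and lies within $\sqrt n\Lambda_{j+1}$ of $F_x$. Define $\varphi_x(a)=e_x(c_x+a)$ for $a\in F_x$ with $|a|\le L$.

Let $x,y\in X_j$ with $d(x,y)\le R$, and let $O$ be the linear part of $g=g_{xy}$. By (4.1), $OW_y\subset2W_x$. So unit vectors of $OF_y$ lie within $2\sqrt n/M$ of $F_x$. Also $gc_y-c_x\in C\theta W_x$. This vector has length at most $CR=:R'$, and lies within $C\theta\Lambda_1$ of $F_x$.

Thus, on the $L$-ball of $F_y$, the map $a\mapsto g(c_y+a)-c_x$ is within $1/2$ of an isometry $g':F_y\to F_x$ with $|g'(0)|\le R'$. This proves (2). ∎

## 5. Proof of Theorem A

Fix $R$, and take $R'$ and the data of Corollary 4.2. The number $L$ will be chosen last. Fix $j$ and write $A=X_j$.

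We construct a map $c:A\to V$ of bounded displacement such that $|c(A\cap B(x,R))|\le C$ for all $x\in A$. Together, these maps for $j=0,\dots,n$ take at most $(n+1)C$ values on each $R/2$-ball. Since $C$ is independent of $R$, this proves Theorem A.

Choose $v(x)\in V$ within $1$ of $\varphi_x(0)$, and put $A_v=\{x\in A:v(x)=v\}$. If $j=0$, take $c(x)=v(x)$. From now on, $j\ge1$.

### Directions of discs

For $u\in S^{j-1}$, put $b_{x,u}=d(\cdot,\varphi_x(Lu/2))$. For $v\in V$ define
$$\|f\|_v=\sup_ze^{-d(v,z)}|f(z)-f(v)|,\qquad d_v(x,y)=\inf_{O\in O(j)}\sup_u\|b_{x,u}-b_{y,Ou}\|_v .$$
Each $d_v$ is a pseudometric on $A$, and
$$d_{v'}\le2e^{d(v,v')}d_v.\tag{5.1}$$

Let $L\to\infty$ while $\varphi_x(0)$ and $\varphi_y(0)$ stay within bounded distance of $v$. Pass to a limit based at $v$. The discs converge to flats $\varphi,\psi:\mathbb R^j\to X_\infty$. By (F3), $d_v(x,y)$ converges to the number $d_v(\varphi,\psi)$ given by the same formula, using the Busemann functions of the rays of $\varphi$ and $\psi$. This number vanishes exactly when the two flats are parallel. In particular, Corollary 4.2(2) gives
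$$\sup\{d_{v(x)}(x,y):x,y\in A,\ d(x,y)\le R\}\longrightarrow0\quad\text{as }L\to\infty.\tag{5.2}$$

**Lemma 5.1.** *There is $m=m(\Pi)$ with the following property. For every $\varepsilon>0$ there are $\delta>0$ and $M$ such that, for all large $L$, every $(A_v,d_v)$ has a partition into at most $M$ sets of diameter at most $\varepsilon$, with each $\delta$-ball meeting at most $m$ of them.*

*Proof.* Let $(X_\infty,v)$ be a pointed member of $\mathcal X$. Cover $X_\infty$ by open balls of radius $2$, with multiplicity at most $\Pi(2,1)$. Pull this cover back to $\partial X_\infty$ by evaluating rays from $v$ at time $t$. The mesh tends to $0$ as $t\to\infty$, so $\dim\partial X_\infty\le\Pi(2,1)$. This is the argument of [Sw].

Let $\widetilde Z$ be the compact space of boundary maps $S^{j-1}\to\partial X_\infty$ of isometric embeddings $\varphi:\mathbb R^j\to X_\infty$ with $d(v,\varphi(0))\le1$. Evaluation at the $2j$ coordinate directions embeds $\widetilde Z$ in $(\partial X_\infty)^{2j}$. Indeed, if the convex function $d(\varphi(\cdot),\psi(\cdot))$ is bounded on the axes, it is bounded.

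The group $O(j)$ acts freely on $\widetilde Z$, and $d_v$ metrizes the quotient $Z$. Free actions of compact Lie groups on metric spaces have local sections [G]. Hence $\dim Z\le2n\Pi(2,1)=:m-1$.

Suppose the lemma fails for some $\varepsilon$. Take counterexamples $A_{v_i}$ with $\delta=1/i$, $M=i$ and $L\ge i$, and pass to a limit $(X_\infty,v)$. Every sequence of discs from the sets $A_{v_i}$ subconverges to a flat as above. Sending each disc to a nearby limit flat therefore gives $\delta_i$-embeddings $A_{v_i}\to Z$ with $\delta_i\to0$.

The compact space $Z$ has a finite partition of mesh less than $\varepsilon/2$ such that all balls of some fixed positive radius meet at most $m$ parts. Pulling it back gives a contradiction. ∎

Put $R_1=R'+5$ and $I=\{(v,w)\in V^2:d(v,w)\le R_1\}$.

**Lemma 5.2.** *For all $W>0$ and $0<\varepsilon<1$ there are $\gamma,\lambda>0$ such that the following holds for all large $L$. For $(v,w)\in I$, let $h_{vw}:A\to[-1,1]$ be $1$-Lipschitz for $d_v$. Then there are functions $h'_{vw}$, $\lambda$-Lipschitz for $d_v$, with $|h'_{vw}-h_{vw}|<\varepsilon$, such that for each $x\in A$ at most $m$ pairs $(v,w)$ satisfy both*
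$$d(v,v(x))\le W\quad\text{and}\quad|h'_{vw}(x)|\le\gamma .$$

*Proof.* Colour $V$ with finitely many colours, so that distinct points of one colour are more than $2W$ apart. We treat the colours in turn. All constants below are independent of $L$ and of the location in $V$.

Suppose the conclusion holds, with some $\gamma$ and $\lambda$, whenever $v(x)$ has an earlier colour. Choose $\varepsilon'>0$ smaller than $\gamma/2$, and smaller than $\varepsilon$ divided by the number of colours. For $u$ of the next colour, let $I_u=\{(v,w)\in I:d(v,u)\le W\}$. These sets are disjoint and have bounded size. By (5.1), the current functions $h_i$, for $i\in I_u$, are uniformly Lipschitz for $d_u$.

Lemma 5.1 yields a uniformly Lipschitz partition of unity $(\psi_k)$ on $A_u$, of bounded size. At most $m$ of the $\psi_k$ are nonzero at any point, and each $h_i$ varies by at most $\varepsilon'/2$ on each support. So $h_i$ is within $\varepsilon'/2$ of a combination $\sum_ka_{ik}\psi_k$ on $A_u$, where the matrix $(a_{ik})$ has bounded size and bounded entries.

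Change the entries by at most $\varepsilon'/2$ so that all minors become nonzero. By compactness, the new matrix can be taken from a fixed finite list. No $m$ rows of such a matrix annihilate a probability vector with at most $m$ nonzero entries. Hence there is a uniform $\gamma'>0$ such that, at each point of $A_u$, fewer than $m$ of the new combinations have absolute value at most $\gamma'$.

Extend each difference $\sum_ka_{ik}\psi_k-h_i$ from $A_u$ to $A$, keeping its Lipschitz constant for $d_u$ and the bound $\varepsilon'$. Add it to $h_i$. The conclusion now holds for one more colour, with $\min(\gamma/2,\gamma')$ in place of $\gamma$ and with a larger $\lambda$. ∎

### Choosing the centres

Let $\operatorname{Tube}(x)$ be the set of points of $V$ within $3$ of $\varphi_x(B^j(R'))$. It contains $v(x)$ and lies in $B(v(x),R_1)$. Put $A_{vw}=\{x\in A_v:w\in\operatorname{Tube}(x)\}$.

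Let $\varepsilon<1/4$ be small in terms of $R'$ and $\Pi$, as required in the Claim below. Define
$$h_{vw}(x)=t_{vw}-\min\big(1,d_v(x,A_{vw})\big),$$
where $t_{vv}=\varepsilon$, and $t_{vw}=3\varepsilon$ for $w\ne v$.

Fix a colouring $\chi:V\to\{1,\dots,k\}$ that distinguishes distinct points at distance at most $R_1$. Apply Lemma 5.2 with $W=(k+2)R_1$. Write $v\to_xw$ if $h'_{vw}(x)>0$. The definitions give three properties.

- **(a)** $v(x)\to_xv(x)$.
- **(b)** If $v\to_xv$, there is $x'\in A_v$ with $d_v(x,x')<2\varepsilon$. Moreover, $v\to_xw$ for every $w\in\operatorname{Tube}(x')$.
- **(c)** If $v\to_xw$, there is $x''\in A_v$ with $d_v(x,x'')<4\varepsilon$ and $w\in\operatorname{Tube}(x'')$.

By induction on $\chi(v)$, call $v$ *$x$-selected* if $v\to_xv$ and no $x$-selected $v'$ of smaller colour has $v'\to_xv$. By (a), there is an $x$-selected vertex $c(x)$ with $c(x)\to_xv(x)$. The map $c$ has bounded displacement.

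Fix $x\in A$, and let $y\in A\cap B(x,R)$. Then $d(v(x),v(y))\le R_1$, so $c(y)\in B(v(x),2R_1)$. The *pattern* of $y$ is the set of arrows $v\to_yw$ with $d(v,v(x))\le W$. It determines which vertices of $B(v(x),2R_1)$ are $y$-selected.

For large $L$, (5.1) and (5.2) give $|h'_{vw}(x)-h'_{vw}(y)|<\gamma$ for all these pairs. By Lemma 5.2, at most $2^m$ patterns occur. The following claim therefore finishes the proof.

**Claim.** *There is $N_0=N_0(\Pi)$ such that, if $\varepsilon$ is small and $L$ is large in terms of $R'$ and $\Pi$, the points $y$ with any one pattern give fewer than $N_0$ values $c(y)$.*

*Proof.* Suppose $y_1,\dots,y_{N_0}$ have the same pattern and the vertices $v_i=c(y_i)$ are distinct. Each $v_i$ is $y_1$-selected, and $v_i\to_{y_1}v(y_i)$. Take $x_i',x_i''\in A_{v_i}$ from (b) and (c), applied to $y_1$. By (b) and the selection rule,
$$\text{no }i\ne l\text{ satisfy both }v_l\in\operatorname{Tube}(x_i')\text{ and }v_i\in\operatorname{Tube}(x'_l).\tag{5.3}$$

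Suppose such configurations exist with $\varepsilon\to0$ and $L\to\infty$. Pass to a limit based at $v(x)$. By (5.1) and (5.2), the discs of $x,y_i,x'_i,x''_i$ converge to parallel flats. Write their parallel set as $\mathbb R^j\times Y$, with $\varphi_x(0)=(0,o)$.

The point $v(y_i)$ is within $2$ of $B^j(R')\times\{o\}$, and within $3$ of $\varphi_{x_i''}(B^j(R'))$. The centres of the discs of $x_i'$ and $x_i''$ are within $2$ of each other. Hence
$$\varphi_{x_i'}(0)\in B^j(3R')\times B(o,7).$$
If $N_0$ is large in terms of $n$ and $\Pi(7,1/2)$, two of these centres, say for $i$ and $l$, have first coordinates within $R'$ and second coordinates within $1$. Then $v_l$ is within $2$ of $\varphi_{x_i'}(B^j(R'))$, and the same holds with $i,l$ exchanged. Far along the sequence, this contradicts (5.3). ∎

This proves Theorem A.

## 6. The exact value

Now let $X$ be any geodesic space of bounded geometry, with net $V$ as before. Let $C_*(V)$ be the oriented chain complex of the full simplex on $V$. Cochains are functionals, so the coboundary of $\eta$ is $\eta\partial$. All chain maps preserve the augmentation.

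A linear map is *controlled* if, for each degree and each $s$, there is $s'$ such that every simplex of diameter at most $s$ is sent to a chain of $\ell^1$-norm at most $s'$ supported within distance $s'$ of it. Every controlled chain map $\Phi$ on $C_*(V)$ satisfies $1-\Phi=\partial H+H\partial$, with $H$ controlled and having the same coefficient ring. To construct $H$, define $H\sigma$ by coning $\sigma-\Phi\sigma-H\partial\sigma$ to a vertex of $\sigma$.

Say that $X$ satisfies $(M_q)$ if there is a controlled integral chain map $P$ on $C_*(V)$ that vanishes in degrees above $q$. This property is invariant under quasi-isometry.

**Lemma 6.1.** *Let $\Gamma$ be of type $FP_\infty$, with $\operatorname{asdim}\Gamma=N<\infty$. Then $H^k(\Gamma;\mathbb Z\Gamma)=0$ for $k>N$. If these groups vanish for all $k>q$, where $q\ge 0$, then $\Gamma$ satisfies $(M_q)$.*

*Proof.* Let $F_*$ be a free resolution of $\mathbb Z$ of finite type. In each degree its $\mathbb Z$-basis consists of finitely many copies of $\Gamma$, so controlled maps make sense. Its finitely supported cochains compute $H^*(\Gamma;\mathbb Z\Gamma)$.

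There is an equivariant chain map $i:F_*\to C_*(\Gamma)$. Up to translation, only finitely many cycles in each $F_k$ have a given bound on norm and diameter. Filling these inductively gives a controlled chain map $j:C_*(\Gamma)\to F_*$. The same argument gives a controlled homotopy from any controlled chain map on $F_*$ to the identity.

Let $k>N$. Choose $c:\Gamma\to\Gamma$ of bounded displacement, taking at most $N+1$ values on each simplex that occurs in $i(F_k)$. Then $jc_*i$ vanishes on $F_k$. Therefore
$$1=\partial H_k+H_{k-1}\partial\quad\text{on }F_k,\tag{$*_k$}$$
with $H_k,H_{k-1}$ controlled. Controlled maps preserve finite support of cochains, so $H^k(\Gamma;\mathbb Z\Gamma)=0$.

Now suppose that $(*_k)$ holds and $k-1>q$. The map $1-\partial H_{k-1}$ on $F_{k-1}$ kills boundaries. Its coordinate functions are thus finitely supported cocycles, and there are finitely many of them up to translation. Choose finitely supported primitives, using finitely many up to translation. These are the coordinate functions of a controlled map $H_{k-2}$ satisfying $(*_{k-1})$.

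Hence $(*_{q+1})$ holds. Let $\pi$ be the identity below degree $q$, equal to $1-\partial H_q$ in degree $q$, and zero above. This is a chain map. Take $P=i\pi j$. ∎

The next lemma is where Section 6 uses the CAT(0) geometry developed above. In its proof, $C$ may also depend on $P$ and $q$.

**Lemma 6.2.** *Suppose that $X$ is complete and CAT(0), and satisfies $(M_q)$ with $q\ge2$. For each $s\ge1$ there is a controlled real chain map $\Psi$ with the following property. For every real $q$-cochain $\eta$ there is an integral $q$-cochain $\eta'$, vanishing wherever $\eta$ does, such that*
$$|(\eta-\eta')(P\Psi\sigma)|\le1\quad\text{for all $q$-simplices $\sigma$ of diameter at most }s .$$

*Proof.* Let $\kappa_v(z)=u_z(v)^2$, with $u_z$ as in Section 2. This is a $C$-Lipschitz partition of unity. For a Lipschitz singular $k$-simplex $f$, put
$$I(f)=\sum_{(v_0,\dots,v_k)}\Big(\int(\kappa_{v_0}f)\,d(\kappa_{v_1}f)\wedge\dots\wedge d(\kappa_{v_k}f)\Big)[v_0,\dots,v_k].$$
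This is integration of Whitney forms, so $I$ is a chain map by Stokes' theorem. Its values are supported on simplices of diameter at most $4$.

For a tuple $z=(z_0,\dots,z_k)$ in $X$, let $[z]$ be the simplex obtained by iterated geodesic coning. It is $C\operatorname{diam}(z)$-Lipschitz. Let $J(z)$ be the alternation of $I([z])$ over the orderings of $z$.

Apply Proposition 4.1 with $R=s$, with $T$ large, and then with $\beta\le T^{-q}$ small. Put $\nu_v=(e_v)_*m_{K_v}$, and define the controlled chain map
$$\Psi[v_0,\dots,v_k]=\int J(z)\,d\nu_{v_0}(z_0)\cdots d\nu_{v_k}(z_k).$$

Round each value of $\eta$ up or down to an integer, independently and with mean $\eta$. Call the result $\eta'$, and put $\Theta(z)=(\eta-\eta')(PJz)$ for $(q+1)$-tuples $z$.

*Stability.* If $\operatorname{diam}z\le CT$ and $d(z_i,z_i')\le t\le2$ for all $i$, then
$$|\Theta(z)-\Theta(z')|\le CtT^{q-1}.\tag{6.1}$$
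Indeed, the geodesic homotopy writes $Jz-Jz'$ as a boundary plus a chain coming from the prisms over the faces. The map $P$ kills the boundary, and the other chain has $\ell^1$-norm at most $CtT^{q-1}$.

*Flat tuples.* Call $z$ *flat* if $z=(e_xa_0,\dots,e_xa_q)$ for some $x$, with each $a_i$ in some $g_{xy}K_y$, where $d(x,y)\le s$. Then $\operatorname{diam}z\le CT$, so $\|Jz\|_1\le CT^q$.

If $\beta$ is small in terms of $T$, every coefficient of $Jz$ is at most $C$ in absolute value. To see this, pass to a limit with $\beta\to0$. Then $[z]$ becomes an affine simplex in a Euclidean convex set. The integrals converge, by weak continuity of Jacobians under uniform convergence with bounded Lipschitz constants. Each limit integral is at most $C$ times the $q$-volume of a part of that simplex of diameter at most $4$.

It follows that $\|Jz\|_2^2\le CT^q$. Since $P$ is controlled, $\|PJz\|_2^2\le CT^q$ as well. Hoeffding's inequality gives
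$$\Pr\big(|\Theta(z)|>T^{q-1/4}\big)\le2\exp(-T^{q-1/2}/C).$$

For each tuple in $V$ that is within $1$ of a flat tuple, choose one such flat tuple, and consider the bad event above. It depends only on values of $\eta'$ within distance $CT$. Balls in $V$ grow at most exponentially, so each event shares variables with at most $e^{CT}$ others.

Since $q-1/2>1$, the Lovász local lemma applies for large $T$. By compactness, it gives one $\eta'$ avoiding all these events. By (6.1), we then have $|\Theta|\le CT^{q-1/4}$ on all flat tuples.

*Conclusion.* Let $\sigma=[v_0,\dots,v_q]$ have diameter at most $s$. Put $x=v_0$, and let $m_i$ be the uniform measure on $g_{xv_i}K_{v_i}$. By (6.1), $(\eta-\eta')(P\Psi\sigma)$ is within $C\beta T^{q-1}\le C/T$ of
$$\int\Theta(e_xa_0,\dots,e_xa_q)\,dm_0\cdots dm_q .$$
The integrand is alternating, so we may replace $m_i$ by $m_i-m_0$ for each $i\ge1$. By (4.1), the integral is at most $(Cs/T)^q\,CT^{q-1/4}$ in absolute value. This tends to $0$ as $T\to\infty$. ∎

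We use Gromov's characterization of asymptotic dimension [BD]. It says that $\operatorname{asdim}X\le N$ if and only if, for each $\lambda>0$, there is a cobounded $\lambda$-Lipschitz map from $X$ to a simplicial complex of dimension at most $N$ with its $\ell^2$ metric. Here *cobounded* means that preimages of open vertex stars are uniformly bounded.

**Proposition 6.3.** *Suppose that $X$ satisfies $(M_q)$ and $\operatorname{asdim}X\le N$. Assume either that $N\ge q+2$, or that $N=q+1\ge3$ and $X$ is complete and CAT(0). Then $\operatorname{asdim}X\le N-1$.*

*Proof.* In this proof, $C$ and $c>0$ depend only on $N$. Let $\Lambda=(100N)^{-1}\mathbb Z^N$. Fix $a\in\mathbb R^N$ with $|a|<1/10$, lying in no proper affine subspace spanned by points of $\Lambda$. We prove:

**(E)** *For each $\lambda>0$ there is $\varepsilon>0$ such that, for every $\varepsilon$-Lipschitz $F:X\to\mathbb R^N$, there is a $C\lambda$-Lipschitz $F':X\to\mathbb R^N$ with $|F'-a|\ge c$ everywhere and $F'=F$ where $|F|\ge1$.*

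Statement (E) implies the proposition. Take a cobounded map $f$ to an $N$-complex, with very small Lipschitz constant. Identify each $N$-simplex $\Delta$, by a similarity, with a fixed regular simplex containing $B(0,2)$. Apply (E) to $f$ followed by nearest point projection to $\Delta$.

On $f^{-1}(\Delta)$, replace $f$ by $F'$ followed by radial projection from $a$ to $\partial\Delta$. This changes nothing on $f^{-1}(\partial\Delta)$. The resulting map to the $(N-1)$-skeleton is cobounded. It is $C\lambda$-Lipschitz because $X$ is geodesic.

To prove (E), take a cobounded $\lambda$-Lipschitz map $g:X\to\mathcal N$ to an $N$-complex. We may assume that $\mathcal N$ is the union of the carriers of the points $g(x)$. For some $s$, we can label the vertices of $\mathcal N$ by points of $V$ so that the labels on the carrier of $g(x)$ lie within $s/2$ of $x$.

Write $1-P=\partial H+H\partial$, with $H$ integral and controlled. If $N=q+1$, take $\Psi$ from Lemma 6.2; otherwise put $\Psi=1$. Write $1-\Psi=\partial H'+H'\partial$, with $H'$ controlled. We choose $\varepsilon$ small after all these choices.

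*Step 1: the obstruction cocycle.* For $v\in V$, let $F_0(v)$ be a point of $\Lambda$ nearest to $F(v)$. For $b\in B(0,1/10)$, map $V\times\{0,1\}$ to $\mathbb R^N$ by
$$(v,0)\mapsto F_0(v)-a,\qquad(v,1)\mapsto F(v)-b .$$
For almost every $b$, the origin is not in the convex hull of any $N$ values. The degree of an affine $N$-simplex over the origin is then a cocycle with values in $\{0,\pm1\}$.

Let $\omega$ and $\omega_b$ be its restrictions to the two copies of $V$. The prism operator gives $\omega-\omega_b=\eta_b\partial$ with $|\eta_b|\le N$. Averaging over $b$ gives
$$\omega=\omega'+\eta\partial,\qquad|\eta|\le N,\qquad|\omega'(\sigma)|\le C(\varepsilon\operatorname{diam}\sigma)^N .$$
The cochains $\omega,\omega',\eta$ vanish on every simplex of diameter at most $1/(20\varepsilon)$ that has a vertex where $|F|\ge1/4$.

*Step 2: a bounded integral primitive.* Since $P$ vanishes in degree $N$, we have $\omega=\omega H\partial$. In degree $N-1$,
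$$\omega H=\omega'H+\eta-\eta P-\eta H\partial .$$
If $N=q+1$, take $\eta'$ from Lemma 6.2. Otherwise $P$ also vanishes in degree $N-1$, and we put $\eta'=0$. Let $\xi=\eta-\eta'$. Since $P\partial=0$ on $N$-chains, $\xi P=\xi P\Psi+\xi PH'\partial$. With $\zeta=\eta H+\xi PH'$, we get
$$\omega H+\eta'P+\zeta\partial=\omega'H+\eta-\xi P\Psi .\tag{6.2}$$

Round $\zeta$ toward zero to an integral cochain $\zeta'$, and put
$$\alpha=\omega H+\eta'P+\zeta'\partial .$$
Then $\alpha$ is integral and $\alpha\partial=\omega$.

Consider simplices of diameter at most $s$. For small $\varepsilon$, the right side of (6.2) is bounded on them by $N+2$, so $|\alpha|\le2N+2$. Moreover, all the operators are controlled and independent of $F$. So, for small $\varepsilon$, $\alpha$ vanishes on those of these simplices that have a vertex where $|F|\ge1/3$.

*Step 3: the new map.* Pull $\alpha$ and $\omega$ back to $\mathcal N$ using the labels. Let $f_0:\mathcal N\to\mathbb R^N$ be affine on simplices and given by $F_0$ on the labels. For small $\varepsilon$, each simplex has image of diameter at most $1/50$, and $|f_0g-F|\le1/50$.

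The image of the $(N-1)$-skeleton misses $a$. The obstruction to extending this restriction to a map $\mathcal N\to\mathbb R^N\setminus\{a\}$ is $\omega$.

Modify $f_0$ on each $(N-1)$-simplex $\tau$ with $\alpha(\tau)\neq0$, relative to its boundary, by $-\alpha(\tau)$ times the generator of $\pi_{N-1}(B(0,1/2)\setminus\{a\})$. The obstruction becomes zero. Keep $f_0$ on all simplices having a label where $|F|\ge2/5$; their faces have not been changed. Extend over the remaining $N$-simplices inside $B(0,1/2)\setminus\{a\}$. Call the result $f_1$.

The data on an altered simplex are the lattice values at its vertices and the values of $\alpha$ on its faces. These range over a finite set that depends only on $N$. After ordering the vertices of $\mathcal N$, we can therefore take all modifications and extensions from a fixed finite list of Lipschitz maps. So $f_1$ is $C$-Lipschitz on each simplex, and $|f_1-a|\ge c$.

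Finally, let $F'=f_1g$ where $|F|\le3/5$, and $F'=F$ where $|F|\ge4/5$. In between, interpolate linearly in $|F|$. In that region $f_1g=f_0g$ is within $1/50$ of $F$. For $\varepsilon\le\lambda$, this proves (E). ∎

**Proof of Theorem C.** Lemma 6.1 gives $q\le\operatorname{asdim}\Gamma$ and $(M_q)$. Proposition 6.3, applied to a Cayley graph, rules out $\operatorname{asdim}\Gamma\ge q+2$. ∎

**Proof of Theorem B.** Put $q=\dim\partial X+1$. If $q\le1$, then $X$ contains no flat plane. So $\Gamma$ is hyperbolic by the Flat Plane Theorem [BH, III.H.1.5], and [BL] applies.

Let $q\ge2$. The group $\Gamma$ is of type $FP_\infty$, because it acts properly and cocompactly on the contractible nerve of an invariant, locally finite cover of $X$ by open balls of a fixed radius. Geoghegan and Ontaneda [GO] proved that $q$ is the largest degree in which $H^*(\Gamma;\mathbb Z\Gamma)\cong H^*_c(X)$ is nonzero.

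By Theorem A, $N=\operatorname{asdim}\Gamma$ is finite. Lemma 6.1 gives $N\ge q$ and $(M_q)$. Proposition 6.3 rules out $N>q$. ∎
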